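\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\WT}{\mathcal{WT}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}
\title{Exact and effective counting on wind-tree models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count closed trajectories in periodic wind-tree billiards with symmetric right-angled obstacles. We prove exact quadratic asymptotics for every table. The error term saves a power under an explicit Diophantine condition, which holds for almost all side lengths and for all algebraic ones. We also show that a power saving fails on a residual set of tables. The main step is an equidistribution theorem for expanding circles in the strata $\Q(1^m,-1^{m+4})$, which has a polynomial rate at Diophantine points.
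\end{abstract}
\maketitle

\section{Introduction}

A periodic wind-tree billiard is played in the complement of a $\Z^2$-periodic array of identical obstacles. In the classical model the obstacles are rectangles. Its recurrence was proved by A.~Avila and P.~Hubert~\cite{AH}, and its diffusion rate was found by V.~Delecroix, P.~Hubert and S.~Leli\`evre~\cite{DHL}. Following V.~Delecroix and A.~Zorich~\cite{DZ}, we allow any right-angled polygon that is aligned with the lattice and has a horizontal and a vertical axis of symmetry. We write $\WT(m)$ for the family of tables whose obstacle has $4m$ convex corners.

Let $N(L,\Pi)$ count the families of closed trajectories of length at most $L$ in $\Pi\in\WT(m)$, up to translation and normalized as in \cite{Pa1} (see \S~\ref{sect:billiards}). A.~Pardo~\cite{Pa1} proved that $N(L,\Pi)\sim c(m)\pi L^2/\Area(\Pi/\Z^2)$ for \emph{almost every} $\Pi$, where
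\[c(m)=\left(20m^2-95m-78+78\cdot4^m\frac{(m!)^2}{(2m)!}\right)\frac1{6\pi^2}.\]
For an arbitrary table he obtained asymptotics only after averaging over $L$, using the work of A.~Eskin, M.~Mirzakhani and A.~Mohammadi~\cite{EMi,EMM}. He later found a power saving for the countably many tables that give Veech surfaces~\cite{Pa2}. For compact surfaces, A.~Nevo, R.~R\"uhr and B.~Weiss~\cite{NRW} proved a power saving at almost every point of each orbit closure. This does not reach billiards, which form a null set in their stratum.

Let $a_1,\dots,a_m$ and $b_1,\dots,b_m$ be the lengths of the horizontal and vertical segments that make up one quarter of the boundary of the obstacle, and put $a_0=b_0=1/2$. Call a real vector $\xi$ \emph{Diophantine} if there is $K>0$ such that every nonzero integer linear form $\ell$ satisfies
\[\ell(\xi)=0\qquad\text{or}\qquad|\ell(\xi)|\geq K^{-1}\|\ell\|^{-K}.\]
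Call $\Pi$ Diophantine if the vector $(a_ib_j)_{0\le i,j\le m}$ is. Almost every table is Diophantine, by the Borel--Cantelli lemma. So is every table with algebraic side lengths, by Liouville's inequality.

\begin{theo}\label{theo:main}
For every $m\geq1$ and every $\Pi\in\WT(m)$ there is $c(\Pi)>0$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item As $L\to\infty$, $\;N(L,\Pi)\sim c(\Pi)\,\pi L^2/\Area(\Pi/\Z^2)$.
\item If $\Pi$ is Diophantine, there is $\kappa=\kappa(\Pi)>0$ such that
\[N(L,\Pi)=c(\Pi)\frac{\pi L^2}{\Area(\Pi/\Z^2)}+O(L^{2-\kappa}).\]
\item If the products $a_ib_j$ are linearly independent over $\mathbb Q$, then $c(\Pi)=c(m)$.
\end{enumerate}
\end{theo}

For example, rectangles of size $2^{-1/2}\times3^{-1/2}$ give
$N(L,\Pi)=L^2/(2\pi(1-6^{-1/2}))+O(L^{2-\kappa})$.
Our proof gives no numerical value for $\kappa$. The hypothesis in (2) cannot be dropped.

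\begin{theo}\label{theo:sharp}
For a residual set of $\Pi\in\WT(1)$, the estimate in Theorem~\ref{theo:main}(2) fails for every $\kappa>0$.
\end{theo}

\subsection{Strategy of the proof}
A table determines a point of the stratum $\Q=\Q_1(1^m,-1^{m+4})$, which we view as a space of hyperelliptic translation surfaces $z=(Y,\omega)$. Call $z$ Diophantine if $\xi_z=[\operatorname{Re}\omega]\wedge[\operatorname{Im}\omega]\in\wedge^2H^1(Y,\R)$ is Diophantine in an integer basis. The remaining notation below is recalled in \S~\ref{sect:background}.

\begin{theo}\label{theo:equi}
Let $z_0\in\Q$, and let $\nu$ be the affine probability measure on its $\mathrm{SL}(2,\R)$-orbit closure $\M$. There is a function $\varepsilon(t)\to0$ such that every bounded Lipschitz function $\varphi$ on $\M$ satisfies
\[\left|\frac1{2\pi}\int_0^{2\pi}\varphi(g_tr_\theta z_0)\d\theta-\int\varphi\d\nu\right|\le\varepsilon(t)\|\varphi\|_{\Lip}.\]
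If $z_0$ is Diophantine, one can take $\varepsilon(t)=Ce^{-\kappa t}$ with $\kappa>0$.
\end{theo}

The case $m=1$ is the stratum $\mathcal H(2)$. O.~Solan~\cite{So} has announced that expanding circles equidistribute for all translation surfaces. Together with \cite{Pa1}, his result would give Theorem~\ref{theo:main}(1). We have not seen his proof and do not use the result. The announcement states no rate.

As in \cite{Pa1}, closed trajectories come from two kinds of cylinders on a compact surface, called good and bad. Theorem~\ref{theo:equi} counts the good ones. For the bad ones we improve the bound $o(L^2)$ of \cite{Pa1}, with no hypothesis on the table.

\begin{theo}\label{theo:bad}
For every $\Pi\in\WT(m)$ there is $\kappa>0$ such that the number of bad cylinders of length at most $L$ is $O(L^{2-\kappa})$.
\end{theo}

To prove Theorem~\ref{theo:equi} we show that a large circle has positive dimension transverse to the orbit, raise this dimension until it is nearly full, and apply the spectral gap. This scheme comes from homogeneous dynamics; see J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes~\cite{BFLM}, and E.~Lindenstrauss, A.~Mohammadi and Z.~Wang~\cite{LMW}. A.~Sanchez~\cite{Sa} carried its last step over to moduli spaces.

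From T.~B\'enard and W.~He~\cite{BH} we take the use of submodularity, and the plan of proving first that no dimension is lost and then that some is gained. For the first point we use a polarization argument modelled on that of E.~Ar\i kan~\cite{Ar}. We reduce the second to the computation behind Marstrand's projection theorem.

\subsection{Structure of the paper}
In \S~\ref{sect:background} we collect the results we use. In \S~\ref{sect:growth} we study the growth of vectors under the Kontsevich--Zorich cocycle. In \S~\ref{sect:gain} we prove the gain of dimension in a single fiber, and in \S~\ref{sect:circles} we deduce Theorem~\ref{theo:equi}. Theorems~\ref{theo:main} and~\ref{theo:bad} are proved in \S~\ref{sect:application}, and Theorem~\ref{theo:sharp} in \S~\ref{sect:sharp}.

\section{Background}\label{sect:background}

The letters $C,c,\kappa$ denote positive constants that may change from line to line. They may depend on $z_0$ and on parameters already fixed.

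\subsection{From billiards to flat surfaces}\label{sect:billiards}
We follow \cite{Pa1}, citing sections of its first arXiv version. The unfolding of $\Pi$ is a $\Z^2$-cover of a compact surface $X\in\mathcal H(2^{4m})$, defined by two integer classes $\mathbf h,\mathbf v$. The number $N(L,\Pi)$ counts the unoriented maximal cylinders of $X$ that have length at most $L$ and whose core curve pairs to zero with $\mathbf h$ and $\mathbf v$.

The surface $X$ is a $(\Z/2)^3$-cover of a sphere $W\in\Q(1^m,-1^{m+4})$, the double of a quarter of a fundamental domain of $\Pi$. It is an unramified fourfold cover of the orientation cover $Y$ of $W$. The surface $Y$ is hyperelliptic of genus $m+1$, its zeros are Weierstrass points, and $\Area(Y)=\Area(\Pi/\Z^2)$. We mark and label all Weierstrass points and let $\Q$ be the space of such surfaces of area one. It is a connected affine invariant manifold on which the absolute periods are local coordinates. The labels determine a cover $X(z)$ for each $z\in\Q$.

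If $z$ comes from $\Pi$, the sides of lengths $a_i$ and $b_j$ lift to a basis of $H_1(Y,\mathbb Q)$. In the dual basis $e_i,e'_j$,
\begin{equation}\label{eq:xi}
\xi_z\ \text{ is proportional to }\ \sum a_ib_j\,e_i\wedge e'_j .
\end{equation}
Hence $z$ is Diophantine when $\Pi$ is.

The classes $\mathbf h$ and $\mathbf v$ lie in flat symplectic planes $F^{+-}$ and $F^{-+}$ of $H^1(X,\R)$. Each plane is the fixed space of a group of four deck transformations. A cylinder is \emph{good} if its core curve projects to zero in both planes. The other cylinders counted by $N(L,\Pi)$ are \emph{bad}.

\begin{theo}[{Pardo \cite[\S\S~5, 7, 8.3]{Pa1}}]\label{theo:Pardo}
For every $\Pi$, the surface $X$ has a good cylinder, and $F^{+-}$ and $F^{-+}$ have nonzero Lyapunov exponents over its orbit closure. For almost every $z\in\Q$, the number of good cylinders of length at most $L$ in $X(z)$ is asymptotic to $c(m)\pi L^2$.
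\end{theo}

\subsection{Orbit closures}
Let $G=\mathrm{SL}(2,\R)$ and
\[g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix},\quad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.\]
If $t\ge0$, $s\in[0,1]$ and $|\theta-\arctan s|\le e^{-2t}$, then $g_tu_s$ and $g_tr_\theta$ differ by a bounded factor on the left. This lets us pass between upper bounds on circles and on horocycle arcs.

Fix $z_0\in\Q$. By \cite{EMi,EMM}, $\M=\overline{Gz_0}$ is an affine invariant manifold with an ergodic affine probability measure $\nu$. If $\M$ crosses itself, we separate its branches. Put
\[\mu_{z,\tau}=\frac1\tau\int_0^\tau\!\!\int_0^1\delta_{g_tu_sz}\d s\d t .\]

\begin{theo}[{\cite[Theorem~2.11, Proposition~2.13]{EMM}}]\label{theo:EMM}
For every weak-$*$ neighborhood $\mathcal U$ of $\nu$ there is a finite union $\mathcal N$ of proper affine invariant submanifolds of $\M$ with the following properties.
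\begin{enumerate}[leftmargin=*]
\item We have $\mu_{z,\tau}\in\mathcal U$ for all large $\tau$, uniformly for $z$ in compact subsets of $\M\setminus\mathcal N$.
\item There is $f_0:\M\to[1,\infty]$, infinite exactly on $\mathcal N$, whose sublevel sets are relatively compact in $\M\setminus\mathcal N$. Bounded elements of $G$ change $f_0$ by bounded factors. There is $b$ such that, for each $a>0$, all large $t$ and all $z$, $\frac1{2\pi}\int f_0(g_tr_\theta z)\d\theta\le af_0(z)+b$.
\end{enumerate}
\end{theo}

\subsection*{The Kontsevich--Zorich cocycle}
All bundles carry the Hodge norm. We write $gv$ for the image of a vector $v$ under the cocycle. On $H^1$ we have $\|gv\|\le\|g\|\|v\|$.

The real tangent bundle $\T\subset H^1$ of $\M$ is flat, symplectic and defined over a totally real number field. Its Galois conjugates $\T^\sigma$ are mutually orthogonal for the Hodge and symplectic forms, and the symplectic projections onto them are orthogonal projections; see \cite{Wr} and \cite[\S~4.2]{EFW}. Write $\T=\mathcal P\oplus V$, where $\mathcal P$ is the tautological plane and $V$ its symplectic complement. Put
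\[n=\dim V,\qquad\VV=V\otimes\mathbb C=V\oplus V,\qquad d=2n.\]
Then $\VV$ is the normal bundle to the $G$-orbits, and $n=0$ exactly when $z_0$ is a Veech surface. On $\VV=V\otimes\R^2$ the group $G$ acts on both factors, so $\|gw\|\le\|g\|^2\|w\|$.

\begin{theo}\label{theo:hull}
The algebraic hull of the cocycle on $\T$ is $H=\Sp(V)\times\mathrm{SL}(2,\R)$, and on each other $\T^\sigma$ it is $\Sp(\T^\sigma)$. The Lyapunov spectra on $V$ and on the other $\T^\sigma$ are simple. If $n>0$, the exponents on $V$ satisfy $1>\lambda_1>\lambda_2>\dots>\lambda_n=-\lambda_1$.
\end{theo}

The hulls are computed in \cite[Theorem~1.2]{EFW}. Simplicity then follows from \cite[Corollary~5.5(ii)]{BF}: a Zariski dense integrable cocycle into a simple Lie group, over an ergodic probability preserving action of $\mathrm{PSL}(2,\R)$, has simple spectrum along the diagonal subgroup. The inequality $\lambda_1<1$ is due to Forni~\cite{Fo}.

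By an \emph{irreducible bundle} we mean a continuous normed vector bundle over $\M$ with a linear $G$-action, in which bounded sets of $G$ act with uniformly bounded norms, and which has no proper nonzero $\nu$-measurable invariant subbundle. By Theorem~\ref{theo:hull}, every irreducible representation of one of the hulls gives such a bundle.

\begin{theo}[Bonatti--Eskin--Wilkinson \cite{BEW}]\label{theo:BEW}
Let $E$ be an irreducible bundle. A probability measure on $\mathbb P(E)$ that projects to $\nu$ and is invariant under all $g_t$ and $u_s$ is carried by the top Oseledets subspace.
\end{theo}

\subsection*{Mixing and the systole}
In period coordinates the Hodge norm defines a Riemannian metric on $\M$, for which each $g\in G$ is $\|g\|^2$-Lipschitz. Let $\|\varphi\|_{\Lip}$ be the sum of $\sup|\varphi|$ and the Lipschitz constant. The spectral gap of Avila--Gou\"ezel~\cite{AG}, together with \cite{Ra}, gives
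\begin{equation}\label{eq:mixing}
\Big|\int\varphi(gz)\varphi(z)\d\nu\Big|\le C\|g\|^{-c}\|\varphi\|_{\Lip}^2\qquad\text{if }\int\varphi\d\nu=0 .
\end{equation}
Let $\sys(z)$ be the length of a shortest saddle connection, and let $N_2(z)$ be the number of cylinders of length at most $2$ in $X(z)$. By \cite[Theorems~5.1 and~5.2]{EMa},
\begin{equation}\label{eq:EM}
N_2(z)\le C\sys(z)^{-3/2},\qquad\sup_{t\ge0}\int_0^{2\pi}\sys(g_tr_\theta z_0)^{-7/4}\d\theta<\infty .
\end{equation}

\subsection{Local coordinates}\label{sect:charts}
Let $B_r\subset\VV_z$ be the ball of radius $r$. Let $U_r\subset G$ be the ball about the identity for the invariant metric induced on orbits, and $|U_r|$ its Haar measure. For small $w\in\VV_z$, let $z+w$ be the surface with periods $[\omega]+w$, rescaled to area one. Then
\[g(z+w)=gz+gw .\]

We recall why period coordinates are controlled by a power of the systole. The edges of a Delaunay triangulation of $z$ have lengths between $\sys(z)$ and $C/\sys(z)$, and its angles are at least $c\sys(z)^2$. An edge and its image under the hyperelliptic involution form a closed curve. Using piecewise linear representatives and Poincar\'e duality, one sees that the Hodge norm of a class and its largest period on these curves are comparable within a factor $C\sys(z)^{-C}$. A much smaller change of periods is therefore realized by a piecewise affine map with derivative near the identity. Such a map nearly preserves Hodge norms. Two surfaces obtained in this way are isomorphic only if their periods agree, as one sees by matching edges from a regular marked point onwards.

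So there is $C_0\ge1$ such that, for $\epsilon\le\sys(z)^{C_0}/C_0$, the following hold.
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item The map $(h,w)\mapsto h(z+w)$ is a $2$-bi-Lipschitz chart on $U_{10\epsilon}\times B_{10\epsilon}$. On its image, Hodge norms and systoles vary by a factor at most $2$, and $\nu$ is uniformly comparable to $\mathrm{d}h\d w$.
\item Let $z'=h_0(z+w_0)$ with $(h_0,w_0)\in U_\epsilon\times B_\epsilon$, and let $v\in\VV_{z'}$ have norm at most $\epsilon$. Then $z'+v=h_v(z+w_v)$, where $\dist(h_v,h_0)=O(\epsilon^2)$ and $w_v=w_0+v+O(\epsilon^2)$. The map $v\mapsto w_v$ is an open embedding.
\end{enumerate}
For the assertion on $\nu$, note that $\nu$ comes from the symplectic volume on $\T$, which is also its Hodge volume. Property (C2) is Taylor's formula, together with the fact that both $v$ and $w_v$ parametrize the tautological plane of $z'+v$. We fix
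\[\kappa_0=1/(100C_0).\]

\section{Growth of vectors}\label{sect:growth}

Call a sequence $(z_j,\tau_j)$ \emph{generic} if $\tau_j\to\infty$ and $\mu_{z_j,\tau_j}\to\nu$. We omit the index $j$.

\begin{lemm}\label{lemm:growth}
Let $E$ be an irreducible bundle with top exponent $\lambda$. Let $(z,\tau)$ be generic, let $v\in E_z$ be any sequence of unit vectors, and let $s$ be uniform in $[0,1]$. Then $\frac1\tau\log\|g_\tau u_sv\|$ and $\frac1\tau\log\|g_\tau u_s|_{E_z}\|$ both tend to $\lambda$ in probability.
\end{lemm}

\begin{proof}
Cut $[0,\tau]$ into intervals of a fixed length $l$ and average over the position of the cuts. Subadditivity gives
\[\limsup\ \E\Big(\frac1\tau\log\|g_\tau u_s|_{E_z}\|-\lambda\Big)_+\le\int\Big(\frac1l\log\|g_l|_{E_y}\|-\lambda\Big)_+\d\nu(y).\]
The right side tends to $0$ as $l\to\infty$.

Now lift $\mu_{z,\tau}$ to $\mathbb P(E)$ using $v$. Every limit of these lifts satisfies the hypotheses of Theorem~\ref{theo:BEW}. It therefore gives integral $\lambda$ to the bounded continuous function $[v']\mapsto\log(\|g_1v'\|/\|v'\|)$. Hence $\E\frac1\tau\log\|g_\tau u_sv\|\to\lambda$. Together with the upper bound, this proves both claims.
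\end{proof}

The next lemma turns convergence in probability into exponential bounds. A \emph{height function} is a Borel function $f:\M\to[1,\infty]$ such that $\int f(hg_tr_\theta z_0)\d\theta$ is bounded for $t\ge0$ and $\|h\|\le5$. When $e^{2\tau}$ is an integer, a \emph{$\tau$-step} is the random element $g=g_\tau u_s$, with $s$ uniform in $e^{-2\tau}\Z\cap[0,1)$. A product of $k$ independent $\tau$-steps is a $k\tau$-step.

\begin{lemm}\label{lemm:drift}
Suppose that $\zeta(z,\tau)\in[0,1]$ tends to $0$ along every generic sequence, and let $0<\zeta_0<1$. There are a height function $f$ and arbitrarily large $\tau$ such that, for a $\tau$-step $g$ and all $z$,
\[\E f(gz)\le2f(z),\qquad\E[\chi(g)f(gz)]\le\zeta_0f(z)\]
whenever $0\le\chi\le1$ and $\E\chi(g)\le\zeta(z,\tau)$.
\end{lemm}

\begin{proof}
Put $\zeta_1=\zeta_0^2/3$. There is a neighborhood $\mathcal U$ of $\nu$ such that $\zeta(z,\tau)\le\zeta_1$ whenever $\tau$ is large and $\mu_{z,\tau}\in\mathcal U$. Apply Theorem~\ref{theo:EMM} to $\mathcal U$. For a suitable constant $b'$, the function $f_1=1+f_0/b'$ satisfies
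\[\E f_1(gz)\le2+\zeta_1f_1(z)/2\le3f_1(z)\]
for all large $\tau$. If $f_1(z)\ge4/\zeta_1$, this gives $\E f_1(gz)\le\zeta_1f_1(z)$. The other points lie in a compact subset of $\M\setminus\mathcal N$, so they satisfy $\zeta(z,\tau)\le\zeta_1$ for large $\tau$. Take $f=f_1^{1/2}$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:LD}
Let $E$ be an irreducible bundle with top exponent $\lambda>0$. There are $c>0$ and a height function $f$ such that, for all $z$, all unit $v\in E_z$ and all $T\ge0$,
\[\Leb\{s\in[0,1]:\|g_Tu_sv\|\le e^{cT}\}\le Cf(z)e^{-cT}.\]
For unit $v\in E_{z_0}$ we also have $\Leb\{\theta:\|g_Tr_\theta v\|\le e^{cT}\}\le Ce^{-cT}$.
\end{prop}

\begin{proof}
Let $\zeta(z,\tau)$ be the supremum, over unit $v\in E_z$, of the probability that a $\tau$-step satisfies $\|gv\|\le e^{\lambda\tau/2}$. By Lemma~\ref{lemm:growth}, we may apply Lemma~\ref{lemm:drift}. We always have $\|gv\|\ge e^{-C\tau}\|v\|$. With $\epsilon=J/\tau$ we get
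\[\E\big[\|gv\|^{-\epsilon}f(gz)\big]\le(2e^{-J\lambda/2}+e^{CJ}\zeta_0)\,\|v\|^{-\epsilon}f(z).\]
Choose $J$, and then $\zeta_0$, so that the factor is at most $1/2$. Iteration gives $\int_0^1\|g_Tu_sv\|^{-\epsilon}\d s\le C2^{-T/\tau}f(z)$, and Markov's inequality proves the first claim. For the second, decrease $c$ and cover the circle by finitely many arcs based at points $r_\theta z_0$ where $f$ is finite.
\end{proof}

\section{The cocycle increases dimension}\label{sect:gain}

In this section $n>0$. For $z\in\M$ put
\[\Lambda_{T,s}=\{w\in\VV_z:\|g_Tu_sw\|\le1\},\qquad E_{T,s}=\{v\in V_z:\|g_Tu_sv\|\le1\}.\]
Up to a bounded factor,
\begin{equation}\label{eq:shape}
\Lambda_{T,s}=\{(x,y):x+sy\in e^{-T}E_{T,s},\ y\in e^TE_{T,s}\}.
\end{equation}
We normalize volume by $|B_1|=1$, so that $|\Lambda_{T,s}|=1$. The mass of a measure $\eta$ is denoted by $\|\eta\|$.

\begin{theo}\label{theo:gain}
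Let $0<\alpha<1$. There are $c>0$ and a height function $f$ with the following property. Let $z\in\M$ and $T\ge1$, and let $\eta$ be a finite measure on $\VV_z$ such that
\[\eta(w+B_{e^r})\le Ke^{\alpha dr}\qquad\text{for all $w$ and all }|r|\le3T.\]
Then
\[(\eta\times\Leb)\{(w,s)\in\VV_z\times[0,1]:\eta(w+\Lambda_{T,s})>Ke^{-cT}\}\le Cf(z)e^{-cT}\|\eta\|.\]
\end{theo}

A \emph{body} is a symmetric convex body. By John's theorem it is an ellipsoid up to a bounded factor, and we speak of its semi-axes in this sense. Given $\eta$, $\tau$ and a body $\Lambda$, put
\[M(w)=\sup_{|r|\le3\tau}e^{-\alpha dr}\eta(w+B_{e^r}),\qquad
\psi_w(\Lambda)=\log\frac{M(w)\,|\Lambda|^\alpha}{\eta(w+\Lambda)}.\]
The theorem reduces to the following statement, which has no rate. Its proof is postponed to \S~\ref{sect:proof-gain}.

\begin{prop}\label{prop:gain}
There is $c_0>0$ such that, for every generic sequence $(z,\tau)$ and every sequence of probability measures $\eta$ on $\VV_z$,
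\[(\eta\times\Leb)\{(w,s):\psi_w(\Lambda_{\tau,s})\le2c_0\tau\}\longrightarrow0 .\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo:gain}]
Let $\zeta(z,\tau)$ be the supremum, over probability measures $\eta$, of the probability that $\psi_w(g^{-1}B_1)\le c_0\tau$, where $g$ is a $\tau$-step. Rounding $s$ to $e^{-2\tau}\Z$ changes $\Lambda_{\tau,s}$ by a bounded factor. So $\zeta\to0$ along generic sequences, by Proposition~\ref{prop:gain} and Lemma~\ref{lemm:submodular} below.

Let $\epsilon=J/\tau\le1$. For a finite measure $\eta$ put
\[\Phi(\Lambda)=|\Lambda|^{-\epsilon\alpha}\int\eta(w+\Lambda)^\epsilon\d\eta(w).\]
The integral is comparable to $\sum\eta(Q)^{1+\epsilon}$, summed over any tiling by translates of a box comparable to $\Lambda$. The constants do not depend on $\epsilon$.

Let $\mathcal R\subset[-3\tau,3\tau]$ be a grid containing both endpoints, with step at most $c_0\tau/(2d)$ and with cardinality independent of $\tau$. If $\psi_w(g^{-1}B_1)>c_0\tau$, then
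\[\eta(w+g^{-1}B_1)\le e^{-c_0\tau/2}\max_{r\in\mathcal R}e^{-\alpha dr}\eta(w+B_{e^r}).\]
To treat the other points, tile $\VV_z$ by cubes $Q$ of side $e^{3\tau}$, and let $3Q$ be the concentric triple of $Q$. Put
\[\chi(g)=\frac{\sum_Q\eta(3Q)^\epsilon\,\eta\{w\in Q:\psi_w(g^{-1}B_1)\le c_0\tau\}}{\sum_Q\eta(3Q)^{1+\epsilon}} .\]
For $w\in Q$, the number $\psi_w(g^{-1}B_1)$ does not change if $\eta$ is replaced by its normalized restriction to $3Q$. Hence $\E\chi(g)\le\zeta(z,\tau)$. We obtain
\[\Phi(g^{-1}B_1)\le\big(e^{-c_0J/2}+Ce^{3dJ}\chi(g)\big)\sum_{r\in\mathcal R}\Phi(B_{e^r}),\]
where $C$ depends only on $d$. Choose $J$ large, and then $\zeta_0$ small in Lemma~\ref{lemm:drift}. This gives $f$ and $\tau$ with
\[\E\big[\Phi(g^{-1}B_1)f(gz)\big]\le\frac{f(z)}{2\,\#\mathcal R}\sum_{r\in\mathcal R}\Phi(B_{e^r}).\]
The inequality holds for all $z$ and $\eta$, hence at all scales, so it can be iterated. For a $k\tau$-step $g$ we get $\E\Phi(g^{-1}B_1)\le2^{-k}f(z)\sup_{|r|\le3k\tau}\Phi(B_{e^r})$. With $k=\lfloor T/\tau\rfloor$, this gives
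\[\int_0^1\Phi(\Lambda_{T,s})\d s\le C2^{-T/\tau}f(z)K^\epsilon\|\eta\|.\]
Markov's inequality finishes the proof.
\end{proof}

\subsection{No dimension is lost}
Fix sequences $(z,\tau)$ and $\eta$ as in Proposition~\ref{prop:gain}. The point $w$ has law $\eta$, and all random bodies are independent of $w$. We write $o(\tau)$ for a random variable whose quotient by $\tau$ tends to $0$ in probability. Two numbers or bodies are related by $\approx$ if they agree up to a factor $e^{o(\tau)}$.

\begin{lemm}\label{lemm:submodular}
If $\Lambda\approx\Lambda'$, then $\psi_w(\Lambda)=\psi_w(\Lambda')+o(\tau)$. For any two random bodies,
\[\psi_w(\Lambda\cap\Lambda')+\psi_w(\Lambda+\Lambda')\le\psi_w(\Lambda)+\psi_w(\Lambda')+o(\tau).\]
\end{lemm}

\begin{proof}
Tile the space by translates of a box $Q_0$, and let $Q(w)$ be the tile containing $w$. For $K\ge1$,
\[\int\frac{\eta(w+KQ_0)}{\eta(Q(w))}\d\eta(w)\le\sum_Q\eta(Q+KQ_0)\le(CK)^d.\]
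With Markov's inequality this proves the first claim. It also allows us to replace $w+\Lambda$ by the tile of $w$ in any tiling by boxes comparable to $\Lambda$.

Two ellipsoids can be diagonalized simultaneously. So we may take $\Lambda$ and $\Lambda'$ to be dyadic boxes in one basis, and we see that $|\Lambda\cap\Lambda'||\Lambda+\Lambda'|$ is comparable to $|\Lambda||\Lambda'|$. Let $Q,Q'$ be the two tilings and $Q''$ their finest common coarsening. Summing over tiles gives
\[\int\frac{\eta(Q(w))\,\eta(Q'(w))}{\eta(Q(w)\cap Q'(w))\,\eta(Q''(w))}\d\eta(w)\le1,\]
and the second claim follows from Markov's inequality.
\end{proof}

Put $\gamma=1-\lambda_1$, and choose $t=\gamma\tau/2+O(1)$ with $e^{2t}$ an integer. A \emph{cluster} is a finite family of points $s_i=\bar s+e^{-2t}s_i'$, where $\bar s$ is uniform in $e^{-2t}\Z\cap[0,1)$, the $s_i'$ are uniform in $[0,1]$, and all these are independent. Each $s_i$ is uniform in $[0,1]$, and
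\begin{equation}\label{eq:split}
g_\tau u_{s_i}=(g_{\tau-t}u_{s_i'})(g_tu_{\bar s}).
\end{equation}

The measure $\mu_{z,\tau}$ is a convex combination of $\mu_{z,t}$ and of the mean of $\mu_{g_tu_{\bar s}z,\tau-t}$, with weights bounded below. All these measures are asymptotically invariant under the diagonal flow, for which $\nu$ is ergodic. Hence $(z,t)$ is generic, and $\mu_{g_tu_{\bar s}z,\tau-t}\to\nu$ in probability. So Lemma~\ref{lemm:growth} applies to both factors in \eqref{eq:split}. Since it holds for every sequence of vectors, it also holds for a random vector that is independent of the factor being applied.

A \emph{word} is a random body given by a fixed finite expression in $\cap$ and $+$. Its \emph{letters} are bodies $\Lambda_{\tau,s}$, with $s$ taken from finitely many independent clusters, and nonrandom balls $B_{e^r}$ with $|r|\le2\tau$. Letters may be repeated. The semi-axes of a word lie between $ce^{-2\tau}$ and $Ce^{2\tau}$. The next lemma says that a word has no preferred direction.

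\begin{lemm}\label{lemm:isotropy}
For each word $\Lambda$ there are nonrandom $r\le R$ such that its inradius is $\approx r$ and its circumradius is $\approx R$. Moreover, every unit vector $v$ independent of $\Lambda$ satisfies
\[\sup\{a:av\in\Lambda\}\approx r,\qquad\sup_{v'\in\Lambda}\langle v,v'\rangle\approx R.\]
\end{lemm}

\begin{proof}
Suppose that $\Lambda$ involves $k$ points in $l$ clusters. Let $\mathbf g\in H^k$ list the corresponding values of the cocycle, in unitary frames. We claim that, for every representation of $H^k$, every nonrandom vector $\xi\ne0$ in it, and every fixed $h\in H$ acting diagonally,
\begin{equation}\label{eq:generic}
\|\mathbf g\xi\|\approx\|\mathbf gh\xi\|\approx\text{a nonrandom number}.
\end{equation}
By \eqref{eq:split}, $\mathbf g=\mathbf g'\bar{\mathbf g}$, where $\bar{\mathbf g}$ lies in the subgroup $H^l$ with one diagonal factor per cluster. Split the representation into $H^k$-irreducible pieces, and split these further into $H^l$-irreducible pieces. Apply Lemma~\ref{lemm:growth} to one factor at a time. Up to $\approx$, the element $\bar{\mathbf g}$ multiplies the norm of each small component of $\xi$ by a nonrandom number that depends only on the piece. Then $\mathbf g'$ does the same to each large component. The element $h$ preserves the small pieces and changes norms by a bounded factor. This proves \eqref{eq:generic}.

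Let $q$ be the number of letters, counted with repetition. Let $H^k$ act on $\VV_z^q$, letter by letter, with the trivial action for balls. By induction on the expression, there are a nonrandom linear map $L:\VV_z\to\VV_z^q$ and a nonrandom subspace $L_0$ such that the gauge $\|v\|_\Lambda$ is comparable to
\[\min\{\|\mathbf g\tilde v\|:\tilde v\in Lv+L_0\}=\frac{\|\mathbf g(\xi_0\wedge Lv)\|}{\|\mathbf g\xi_0\|},\]
where $\xi_0$ is the exterior product of a basis of $L_0$. Replacing $\mathbf g$ by $\mathbf gh$ replaces $\Lambda$ by $h^{-1}\Lambda$, up to a bounded factor. So \eqref{eq:generic} shows that $\|hv\|_\Lambda\approx\|v\|_\Lambda\approx$ a nonrandom number.

Since $H$ acts irreducibly on $\VV_z$, there are finitely many $h_i\in H$ such that, for every unit $v$, the convex hull of the vectors $\pm h_iv$ contains a fixed ball. Hence $\|v\|_\Lambda\approx\max_{\|v'\|=1}\|v'\|_\Lambda$. This proves the assertions on $r$. Those on $R$ follow in the same way from the polar body, which is a word in the dual representation.
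\end{proof}

\begin{lemm}\label{lemm:noloss}
Every word satisfies $\psi_w(\Lambda)\ge-o(\tau)$.
\end{lemm}

\begin{proof}
Fix an integer $J$ and take independent copies of $\Lambda$ indexed by $\{0,1\}^J$. For $i=1,\dots,J$ in turn, pair the bodies whose indices differ only in digit $i$. Replace the member with digit $0$ by the intersection of the pair, and the other by the sum. Just before step $i$, the expression of a body depends only on the first $i-1$ digits of its index, and it involves only the initial copies that share its remaining digits. So paired bodies are independent copies of one word.

Let $\Lambda',\Lambda''$ be such a pair, with radii $r,R$. Put $a'=\log(|\Lambda'|/|\Lambda'\cap\Lambda''|)$, and define $a''$ likewise. By Lemma~\ref{lemm:isotropy}, $\Lambda''$ extends only to distance $\approx r$ along the longest axis of $\Lambda'$. Hence $a',a''\ge\log(R/r)-o(\tau)$. The step preserves the sum of the two log-volumes up to $O(1)$, so it increases the sum of their squares by $2a'a''+O(\tau)$.

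All log-volumes are at most $3d\tau$ in absolute value. Therefore there is a stage at which the mean of $\log(R/r)$ over the $2^J$ bodies is at most $C\tau/\sqrt J$, with $C$ independent of $J$.

Comparison with the circumscribed ball gives $\psi_w\ge-d\log(R/r)-o(\tau)$ for each word. By Lemma~\ref{lemm:submodular}, a step increases the mean of $\psi_w$ by at most $o(\tau)$. So the mean of $\psi_w$ over the initial copies is at least $-Cd\tau/\sqrt J-o(\tau)$.

Suppose that, along a subsequence, $\psi_w(\Lambda)\le-\epsilon\tau$ with probability at least $\epsilon>0$. By Jensen's inequality, all the copies satisfy this at once with probability at least $\epsilon^{2^J}$. For large $J$ this is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gain}}\label{sect:proof-gain}
By Lemmas~\ref{lemm:submodular} and~\ref{lemm:noloss}, the value of $\psi_w$ on a word is at most the sum of its values on the letters, plus $o(\tau)$. We shall construct a word $\Theta$, with no balls among its letters, such that
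\begin{equation}\label{eq:tube}
\psi_w(\Theta)\ge\min(\alpha,1-\alpha)(\lambda_1-\lambda_2)\,t-o(\tau).
\end{equation}
This suffices. Indeed, if $\Theta$ has $q$ letters and $c_0$ is small, the probability that all letters satisfy $\psi_w\le2c_0\tau$ then tends to $0$. By Jensen's inequality, that probability is at least the $q$th power of the probability in the proposition.

We use the following observation twice.
\begin{itemize}[leftmargin=2em]
\item[$(*)$] Take $k$ independent bodies, with $k$ at most the dimension. Suppose that each has circumradius $\approx R$, and width $\approx R$ in every direction independent of it. Then their sum has at least $k$ semi-axes $\approx R$.
\end{itemize}
To see this, choose in each body in turn a vector whose component orthogonal to the earlier choices is $\approx R$.

\subsection*{Step 1: returning to time $t$}
Take a cluster of $2d$ points and put
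\[D=\sum_{i=1}^d(\Lambda_{\tau,s_{2i-1}}\cap\Lambda_{\tau,s_{2i}}).\]
Condition on $\bar s$ and work at the point $g_tu_{\bar s}z$. There, by Lemma~\ref{lemm:growth}, the bodies $E_{\tau-t,s_i'}$ have extreme semi-axes $\approx e^{\pm\lambda_1(\tau-t)}$. Since $|s'_{2i-1}-s'_{2i}|\approx1$, formula \eqref{eq:shape} shows that each summand has circumradius $\approx e^{-\gamma(\tau-t)}$. By Lemma~\ref{lemm:isotropy} at that point and by $(*)$, the sum is $\approx$ the ball of this radius. Back at $z$, this means
\[D\approx e^{-\gamma(\tau-t)}\Lambda_{t,\bar s}\approx\{x+\bar sy\in e^{-2t}E,\ y\in E\},\qquad E=e^{t-\gamma(\tau-t)}E_{t,\bar s}.\]
Put $\varrho=e^{-\gamma\tau+2\gamma t}$. By Lemma~\ref{lemm:growth}, applied to the irreducible components of the exterior powers of $V$, the semi-axes of $E$ are $\approx\varrho e^{(\lambda_1-\lambda_i)t}$. The largest is $\approx1$.

\subsection*{Step 2: strips}
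Let $s$ be an independent uniform point, that is, a new cluster with one point. The circumradius of $e^{-\tau}E_{\tau,s}$ is $\approx e^{-\gamma\tau}$, and the inradius of $e^\tau E_{\tau,s}$ is $\approx e^{\gamma\tau}$. So $e^{-\tau}E_{\tau,s}\subset E\subset e^\tau E_{\tau,s}$ with probability tending to one. Since $|s-\bar s|\approx1$, the image of $D$ under $(x,y)\mapsto x+sy$ is $\approx E$. It follows from \eqref{eq:shape} that
\begin{equation}\label{eq:strip}
D+\Lambda_{\tau,s}\approx\{x+sy\in E,\ y\in e^\tau E_{\tau,s}\}.
\end{equation}

\subsection*{Step 3: a tube inside a plate}
Take independent copies $(D_i,E_i)$, $1\le i\le n$, of $(D,E)$. Put
\[E^+=E_1\cap\dots\cap E_{n-1},\qquad E^-=E^+\cap E_n.\]
By Lemma~\ref{lemm:growth}, $(*)$ applies to the polars of the $E_i$. Hence $E^-$ is $\approx$ the ball of radius $\varrho$, and $E^+$ has $n-1$ semi-axes $\approx\varrho$. Write $\varrho e^\ell$ for its longest semi-axis. Testing on a vector orthogonal to the shortest axes of $E_1,\dots,E_{n-1}$, we find
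\[(\lambda_1-\lambda_2)t-o(\tau)\le\ell\le2\lambda_1t+o(\tau).\]
Let $s,s',s''$ be three further independent points, and put $S_k(s)=\bigcap_{i\le k}(D_i+\Lambda_{\tau,s})$. By \eqref{eq:strip},
\begin{align*}
S_{n-1}(s')\cap S_{n-1}(s'')&\approx E^+\times E^+,\\
\Theta:=S_n(s)\cap S_{n-1}(s')&\approx\{x+sy\in E^-,\ y\in E^+\}.
\end{align*}
In particular $|\Theta|\approx\varrho^de^\ell$.

\subsection*{Step 4: turning the tube}
For $0\le u\le2t$ put $P_u=(E^+\times E^+)\cap B_{\varrho e^u}$. This body is $\approx$ a word, does not depend on $s$, and has volume $\approx\varrho^de^{2\min(u,\ell)}$. Choose a nonrandom $K=e^{o(\tau)}\geq1$ such that, with probability tending to one,
\[\Theta\subset\Theta':=KP_{2t}\cap\{\|x+sy\|\le K\varrho\}.\]
Lemmas~\ref{lemm:submodular} and~\ref{lemm:noloss} give
\[\eta(w+KP_u)\le M(w)\,\varrho^{\alpha d}e^{2\alpha\min(u,\ell)+o(\tau)}.\]
By monotonicity in $u$, this holds for all $u$ at once.

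A vector of norm at least $K\varrho e^{u-1}$ satisfies $\|x+sy\|\le K\varrho$ only for a set of $s\in[0,1]$ of measure $O(e^{-u})$. Summing over shells of unit width in $u$, we get
\[\int_0^1\eta(w+\Theta')\d s\le M(w)\,\varrho^{\alpha d}\,e^{\max(0,2\alpha-1)\ell+o(\tau)}.\]
By Markov's inequality, $\psi_w(\Theta)\ge(\alpha-\max(0,2\alpha-1))\ell-o(\tau)$. This implies \eqref{eq:tube}.\qed

\section{Expanding circles equidistribute}\label{sect:circles}

Let $\Gamma$ be the stabilizer of $z_0$. A \emph{density} is a nonnegative Borel function on $Gz_0\cong G/\Gamma$, extended by zero to $\M$. We integrate densities against Haar measure and put $(g\rho)(y)=\rho(g^{-1}y)$. Let $\rho_t$ be the density of the random point
\[\bar u_pg_{t+b}r_\theta z_0,\qquad(p,b,\theta)\text{ uniform in }[0,1]^2\times[0,2\pi].\]
Uniformly in $t,T\ge0$, and for each height function $f$,
\begin{equation}\label{eq:rho}
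\begin{gathered}
\|h\rho_t-\rho_t\|_1\le C\dist(h,1),\qquad
\Big\|\rho_{t+T}-\int_0^1\bar u_pg_T\rho_t\d p\Big\|_1\le Ce^{-2T},\\
\int(f+\sys^{-1})\rho_t\le C .
\end{gathered}
\end{equation}
For the first bound, write $h\bar u_p=\bar u_{p'}g_{b'}u_s$ and move $u_s$ past $g_{t+b}$, which contracts it. The resulting change of the Iwasawa coordinates $(p,b,\theta)$ is $O(\dist(h,1))$ in the $C^1$ norm. The second bound follows from $g_T\bar u_p=\bar u_{pe^{-2T}}g_T$. The third follows from \eqref{eq:EM} and the definition of a height function.

The \emph{slice} $\rho^z$ of a density is the atomic measure near $0\in\VV_z$ that gives mass $\rho(z+w)$ to $w$. We say that $\rho$ is \emph{$(\delta,K)$-spread} if
\[\rho^z(B_\delta)\le K\qquad\text{whenever }\sys(z)\ge\delta^{\kappa_0}.\]
This property passes to averages and to smaller densities. Put
\[\Err_t(\delta,K)=\inf\Big\{\int(\rho_t-\rho)_+:\rho\text{ is $(\delta,K)$-spread}\Big\}.\]
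We say that $\alpha$ is \emph{attained} if there are $\kappa>0$ and a function $t(\delta)$ such that
\[\Err_t(\delta,\delta^{\alpha d})\le\delta^\kappa\qquad\text{for all small $\delta$ and all }t\ge t(\delta).\]
When $z_0$ is Diophantine we also require $t(\delta)=O(\log1/\delta)$.

\begin{theo}\label{theo:dimension}
If $n>0$, every $\alpha<1$ is attained.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:equi}]
Assume that $\int\varphi\d\nu=0$ and $\|\varphi\|_{\Lip}\le1$. Let $\delta$ be small, and put
\[T=\kappa_0\log(1/\delta),\qquad\Psi(z)=\int_0^1\varphi(g_Tu_sz)\d s.\]
Expanding $\int\Psi^2\d\nu$ and using \eqref{eq:mixing}, we get $\int|\Psi|\d\nu\le\delta^{2a}$ for a constant $a>0$. The function $\Psi$ is $Ce^{2T}$-Lipschitz. The commutation relations used for \eqref{eq:rho} also give
\[|\Psi(hz)-\Psi(z)|\le C\dist(h,1),\quad
\int\varphi(g_{t+T}r_\theta z_0)\d\theta=\int\Psi(g_tr_\theta z_0)\d\theta+O(e^{-2t}).\]

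By Theorem~\ref{theo:dimension}, for $t\ge t(\delta)$ there is a $(\delta,\delta^{d-a})$-spread density $\rho\le\rho_t$ with $\int(\rho_t-\rho)\le2\delta^\kappa$. This is also true when $n=0$. In that case we take $\rho=\rho_t$, which is uniformly bounded, being dominated by an average of translates of a fixed bounded density.

Cover $\{\sys\ge4\delta^{\kappa_0}\}$, with bounded multiplicity, by boxes $Q=U_{\delta/2}(z+B_{\delta/2})$ centered in that set. Integrating slices along $U_{\delta/2}$ gives $\int_Q\rho\le C\delta^{3+d-a}\le C\delta^{-a}\nu(Q)$. Hence
\[\int|\Psi|\rho_t\le C\delta^{-a}\int|\Psi|\d\nu+C\delta e^{2T}+C\delta^{\kappa_0}+2\delta^\kappa\le C\delta^c.\]
Restricting to $p,b\le\beta$ in the definition of $\rho_t$, we find
\[\frac1{2\pi}\int|\Psi(g_tr_\theta z_0)|\d\theta\le\beta^{-2}\int|\Psi|\rho_t+C\beta .\]
Take $\beta=\delta^{c/3}$. The mean of $\varphi$ on the circle of radius $t+T$ is then $O(\delta^{c/3}+e^{-2t})$ for all $t\ge t(\delta)$. Both assertions follow.
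\end{proof}

\subsection{From fibers to the orbit closure}
Fix a height function $f$ and $c_1\in(0,1)$. Let $\delta$ be small, and let
\begin{equation}\label{eq:parameters}
\tfrac12\kappa_0\log(1/\delta)\le T\le\kappa_0\log(1/\delta),\qquad\beta=e^{-c_1T},\qquad\epsilon=\delta^{3/4}.
\end{equation}
Put $Z=\{f+\sys^{-1}\le\beta^{-\kappa_0}\}$. Given a density $\rho\le\rho_t$, define
\[\rho^{(k)}=\frac1{|U_\beta|}\int_{U_{\beta+k\beta^2}}h\rho\d h\qquad(k=0,1,2).\]
Then $\rho^{(k)}(hy)\le\rho^{(k+1)}(y)$ for $h\in U_{\beta^2}$, and $\epsilon$ is much smaller than $\beta^2$. For $z\in Z$, let $\eta_z$ be the slice of $\rho^{(1)}$ at $z$, restricted to $B_\epsilon$. By (C1), the chart at $z$ is injective on $U_{2\beta}\times B_\epsilon$, so
\begin{equation}\label{eq:mass}
\|\eta_z\|\le C\beta^{-3}.
\end{equation}
If $\rho$ is $(\delta_1,K_1)$-spread and $\delta^{1.1}\le\delta_1\le\delta^{0.9}$, then
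\begin{equation}\label{eq:ball}
\eta_z(w+B_{\delta_1/10})\le(1+C\beta)K_1\qquad\text{for all }w.
\end{equation}
Indeed, by (C2) the left side is at most the mass of $B_{\delta_1/2}$ for the slice of $\rho^{(2)}$ at $z+w$. That mass is at most $K_1|U_{\beta+2\beta^2}|/|U_\beta|$.

\begin{lemm}\label{lemm:transfer}
Suppose that every $z\in Z$ satisfies
\begin{equation}\label{eq:hyp}
(\eta_z\times\Leb)\{(w,s):\eta_z(w+20\delta\Lambda_{T,s})>K\}\le\beta^2\|\eta_z\|.
\end{equation}
Then $\Err_{t+T}(\delta,K)\le\int(\rho_t-\rho)+C\beta^{\kappa_0}$.
\end{lemm}

\begin{proof}
Let $\{z_i\}$ be a maximal $\epsilon/10$-separated subset of $Z$. The boxes $Q_i=U_{\epsilon/2}(z_i+B_{\epsilon/2})$ cover $Z$, and their doubles have bounded multiplicity. Therefore
\[\sum_i|U_\epsilon|\,\|\eta_{z_i}\|\le C\int\rho^{(2)}\le C.\]
Let $A_s$ be the set of points $h(z_i+w)\in Q_i$, for any $i$, such that $\eta_{z_i}(w+20\delta\Lambda_{T,s})\le K$. By \eqref{eq:hyp}, the mean of $\int_{Z\setminus A_s}\rho^{(0)}$ over $s\in[0,\beta]$ is at most $C\beta$.

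Let $g=\bar u_pg_Tu_s$ with $p,s\in[0,1]$. We claim that $g(\rho^{(0)}\mathbf 1_{A_s})$ is $(\delta,K)$-spread. Let $\sys(z)\ge\delta^{\kappa_0}$ and $z'=g^{-1}z$. We must bound the sum of $\rho^{(0)}\mathbf 1_{A_s}$ over the points $z'+v$ with $\|gv\|\le\delta$. Such vectors satisfy $\|g_Tu_sv\|\le3\delta$ and $\|v\|\le\delta^{0.9}$.

If the sum is not zero, one of these points is $z'+v_0=h(z_i+w_0)$ as in the definition of $A_s$. By (C2), each of the points is then $h_v(z_i+w_v)$, where $h_v\in U_\epsilon$, the $w_v\in B_\epsilon$ are distinct, and $w_v-w_0=v-v_0+O(\delta^{3/2})$. The surfaces $g_Tu_sz'$ and $g_Tu_sz_i$ are at distance at most $\delta^{0.7}$, so their Hodge norms agree within a factor $2$. Hence $w_v\in w_0+20\delta\Lambda_{T,s}$ in $\VV_{z_i}$. Since $\rho^{(0)}(z'+v)\le\rho^{(1)}(z_i+w_v)$, the sum is at most $K$. This proves the claim.

Let $\rho^*$ be the mean of $g(\rho^{(0)}\mathbf 1_{A_s})$ over $p\in[0,1]$ and $s\in[0,\beta]$. It is $(\delta,K)$-spread. By \eqref{eq:rho}, the same mean of $g\rho_t$ is within $C\beta$ of $\rho_{t+T}$ in $L^1$. Also $\int(\rho_t-\rho^{(0)})_+\le\int(\rho_t-\rho)+C\beta$ and $\int_{\M\setminus Z}\rho_t\le C\beta^{\kappa_0}$. Adding these errors bounds $\int(\rho_{t+T}-\rho^*)_+$ as required.
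\end{proof}

\subsection{Very small scales}
From now on $n>0$.

\begin{lemm}\label{lemm:veech}
We have $\#\{g\in\Gamma:\|g\|\le R\}\le CR^{2-c}$ and $\int\rho_t^2\le Ce^{-ct}$.
\end{lemm}

\begin{proof}
Let $\Xi$ be the smallest rational subspace of $\wedge^2H^1$ that contains $\xi_{z_0}$. The section $\xi$ is parallel along $G$-orbits, and $\Gamma$ acts on $H^1$ by integer matrices. So $\Gamma$ fixes $\Xi$ pointwise. Since $\bigoplus_\sigma\wedge^2\T^\sigma$ is rational,
\begin{equation}\label{eq:Xi}
\Xi\subset\bigoplus\nolimits_\sigma\wedge^2\T^\sigma .
\end{equation}
Let $\Omega$ be the span of the bivectors dual to the symplectic forms of the $\T^\sigma$. It is flat and rational, and it does not contain $\xi$. The right side of \eqref{eq:Xi} is the sum of $\R\xi\oplus\Omega$, of $\mathcal P\otimes V$, and of the primitive parts of $\wedge^2V$ and of the other $\wedge^2\T^\sigma$. By Theorem~\ref{theo:hull}, each nonzero summand after the first is irreducible with positive top exponent.

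Suppose that $\Xi\subset\R\xi\oplus\Omega$. Then a nonzero multiple of $\xi_{z_0}$ is a lattice point of $\wedge^2H^1/\Omega$. The same multiple of $\xi_z$ is a lattice point for all $z\in Gz_0$, and so for all $z\in\M$. Thus $\xi$ is locally constant modulo $\Omega$. This is false, since its derivatives span $\mathcal P\otimes V$. Hence $\Gamma$ fixes a unit vector $v$ in one of the irreducible summands.

Let $g=r_\phi g_{T'}r_\theta\in\Gamma$ with $T\le T'\le T+1$. If $|\theta'-\theta|\le e^{-2T}$, then $g_Tr_{\theta'}g^{-1}$ is bounded, so $\|g_Tr_{\theta'}v\|\le C$. As $\Gamma$ is discrete, each $\theta'$ arises from boundedly many $g$. By Proposition~\ref{prop:LD}, there are at most $Ce^{(2-c)T}$ such elements. This proves the first bound, and we may assume that $c<1$.

The density $\rho_t$ is the projection of a function on $G$ bounded by $Ce^{-2t}\mathbf 1_S$, where $S=\{g:\|g\|\le Ce^t\}$. Two hyperbolic discs of radius $2t+O(1)$ with centers $2\log\|g\|$ apart meet in area $O(e^{2t}/\|g\|)$. Therefore
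\[\int\rho_t^2\le Ce^{-4t}\sum_{g\in\Gamma}|S\cap Sg|\le Ce^{-2t}\sum_{g\in\Gamma,\ \|g\|\le Ce^{2t}}\|g\|^{-1}\le Ce^{-2ct}.\qedhere\]
\end{proof}

\begin{lemm}\label{lemm:start}
For each $t\ge1$ there is $\delta_t>0$ such that $\Err_t(\delta,K)\le Ce^{-ct}/K$ for all $\delta\le\delta_t$ and $K>0$. If $z_0$ is Diophantine, one can take $\delta_t=e^{-Ct}$.
\end{lemm}

\begin{proof}
Let $\sys(z)\ge\delta^{\kappa_0}$, and suppose that $w,w'\in B_\delta$ are atoms of $\rho_t^z$. Then $z+w=gz_0$ and $z+w'=g'z_0$, with $\|g\|,\|g'\|\le Ce^t$. Transport cohomology from $z_0$ to $gz_0$, across the chart to $g'z_0$, and back to $z_0$. This gives an integer matrix $A$ with
\[\|A\|\le Ce^{2t},\qquad\|A\xi_{z_0}-\xi_{z_0}\|\le Ce^{2t}\delta.\]
There are finitely many such matrices, so $A\xi_{z_0}=\xi_{z_0}$ once $\delta$ is small in terms of $t$. The coordinates of $A\xi_{z_0}-\xi_{z_0}$ are integer linear forms in $\xi_{z_0}$ with coefficients $O(e^{4t})$. So in the Diophantine case $\delta\le e^{-Ct}$ is small enough.

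It follows that $z+w$ and $z+w'$ have the same tautological plane, and so $w=w'$. Thus $\min(\rho_t,K)$ is $(\delta,K)$-spread. Finally, $\int(\rho_t-K)_+\le K^{-1}\int\rho_t^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:dimension}}
We first show that some $\alpha>0$ is attained. Apply Proposition~\ref{prop:LD} to $\VV$, obtaining $f$ and $c<1$. Take $c_1=c/8$ in \eqref{eq:parameters}, and put $\kappa_1=c\kappa_0/4$ and $\delta_1=\delta^{1+\kappa_1}$.

Let $\rho\le\rho_t$ be $(\delta_1,K_1)$-spread, with $K_1\le1$. A vector of norm at least $\delta_1/10$ lies in $20\delta\Lambda_{T,s}$ only for a set of $s$ of measure at most $Cf(z)e^{-cT}$. By \eqref{eq:mass}, for $z\in Z$ and every $w$,
\[\int_0^1\eta_z\big(w+(20\delta\Lambda_{T,s}\setminus B_{\delta_1/10})\big)\d s\le C\beta^{-4}e^{-cT}\le\beta^3.\]
Together with \eqref{eq:ball}, this gives \eqref{eq:hyp} with $K=K_1+C\beta$. So Lemma~\ref{lemm:transfer} yields
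\begin{equation}\label{eq:step}
\Err_{t+T}(\delta,K_1+\delta^\kappa)\le\Err_t(\delta^{1+\kappa_1},K_1)+\delta^\kappa
\end{equation}
for all $t\geq0$ and all $T$ allowed by \eqref{eq:parameters}.

No multiplicative constant appears in \eqref{eq:step}, so we can chain it over any number of the scales $\delta^{(1+\kappa_1)^i}$, with summable errors. With $j$ scales, the total time can be any number in $[S_j/2,S_j]$, where $S_j=\kappa_0\log(1/\delta)\sum_{i<j}(1+\kappa_1)^i$. These intervals cover $[\log(1/\delta),\infty)$. Hence, for each $S\ge\log(1/\delta)$, there is $\delta'\le e^{-\kappa_1S/\kappa_0}$ such that
\[\Err_{t_0+S}(\delta,K_1+2\delta^\kappa)\le\Err_{t_0}(\delta',K_1)+2\delta^\kappa\qquad(K_1\le1/2).\]
Take $t_0=\log(1/\delta)$, and let $K_1$ be a small power of $\delta$. By Lemma~\ref{lemm:start}, the right side is at most a power of $\delta$ as soon as $\delta'\le\delta_{t_0}$. This holds for all large $S$, and for all $S\ge C\log(1/\delta)$ in the Diophantine case. So some $\alpha>0$ is attained.

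The attained values form an interval. Suppose that its supremum $\alpha^*$ is less than $1$. Let $f$ and $c<1$ be given by Theorem~\ref{theo:gain} for $\alpha^*$. Choose $\alpha<\alpha^*$ with $e_0:=(\alpha^*-\alpha)d<c\kappa_0/4$, and take $T=\kappa_0\log(1/\delta)$ and $c_1=c/4$.

Since $\alpha$ is attained, for large $t$ there is $\rho\le\rho_t$, with $\int(\rho_t-\rho)\le\delta^\kappa$, which is $(\delta_1,\delta_1^{\alpha d})$-spread for every $\delta_1=200\delta e^r$ with $r$ an integer and $|r|\le3T+1$. Indeed, we take the minimum of $O(\log1/\delta)$ densities. In the Diophantine case, $t\ge C\log(1/\delta)$ is large enough. By \eqref{eq:ball},
\[\eta_z(w+20\delta B_{e^r})\le C(\delta e^r)^{\alpha d}\le C\delta^{\alpha^*d-2e_0}e^{\alpha^*dr}\qquad(|r|\le3T).\]
Theorem~\ref{theo:gain}, rescaled by $20\delta$, gives \eqref{eq:hyp} with $K=C\delta^{\alpha^*d-2e_0}e^{-cT}\le\delta^{\alpha^*d+c\kappa_0/2}$. By Lemma~\ref{lemm:transfer}, the value $\alpha^*+c\kappa_0/(2d)$ is attained. This is a contradiction.\qed

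\section{Application to wind-tree models}\label{sect:application}

Let $z_0\in\Q$ be the point given by $\Pi$. We rescale lengths so that $\Area(\Pi/\Z^2)=1$, and write $N=N_{good}+N_{bad}$.

We pass from circles to counts as in \cite{EMa}. Let $\Delta=\{(x,y)\in\R^2:|x|\le y\le1\}$ and $\vartheta_t=\arctan e^{-2t}$. The triangle $g_{-t}\Delta$ lies between two sectors of angle $2\vartheta_t$, with radii $e^t$ and $e^t/\cos\vartheta_t$. Consider any family of cylinders in $X$, with counting function $N_*$. Let $n_*(t,\theta)$ count those members that have a holonomy vector in $\Delta$ after $g_tr_\theta$ is applied. Then
\begin{equation}\label{eq:sector}
4\vartheta_tN_*(e^t)\le\int_0^{2\pi}n_*(t,\theta)\d\theta\le4\vartheta_tN_*(e^t/\cos\vartheta_t).
\end{equation}

\subsection{Proof of Theorem~\ref{theo:bad}}
By symmetry, it suffices to count the bad cylinders whose core curve has nonzero projection to $F=F^{+-}$.

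A $G$-invariant line bundle has exponent zero, because $g_t$ is conjugate to $g_{-t}$. So $F$ is irreducible with positive top exponent, by Theorem~\ref{theo:Pardo}. Over $\M$ this bundle is defined only up to sign. That affects neither norms nor $\mathbb P(F)$, and Theorem~\ref{theo:BEW} can be applied on a double cover. Hence Proposition~\ref{prop:LD} holds for $F$.

The projection to $F$ is an average of four integer isometries. For the cylinders in question, the projection of the core curve is nonzero and symplectically orthogonal to $\mathbf h$ in the plane $F$. So it equals $a\mathbf h$ with $|a|\ge c$. On the other hand, a closed geodesic of length at most $2$ in $X(z)$ has Hodge norm at most $C\sys(z)^{-C}$, as in \S~\ref{sect:charts}. Thus $n_*(t,\theta)\ne0$ implies
\[\|g_tr_\theta\mathbf h\|\le C\sys(g_tr_\theta z_0)^{-C}.\]
By Proposition~\ref{prop:LD} and \eqref{eq:EM}, this happens only on a set of angles of measure $O(e^{-ct})$. Also by \eqref{eq:EM}, $n_*(t,\cdot)$ is bounded in $L^{7/6}$. H\"older's inequality gives $\int n_*(t,\theta)\d\theta=O(e^{-ct/7})$, and \eqref{eq:sector} finishes the proof.\qed

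\subsection{Good cylinders}
Let $\hat N(z)$ be the number of good cylinders of $X(z)$ with a holonomy vector in $\Delta$. By \eqref{eq:EM} and Theorem~\ref{theo:equi}, $\sys^{-7/4}$ is $\nu$-integrable.

\begin{lemm}\label{lemm:regular}
The set of $z\in\M$ such that $\hat N$ is not constant on the ball of radius $\epsilon$ about $z$ has $\nu$-measure $O(\epsilon^c)$.
\end{lemm}

\begin{proof}
Let $a>0$ be small and put $R=\epsilon^{-a}$. Discard the set $\{\sys<1/R\}$, which has measure $O(1/R)$. Cover the rest, with bounded multiplicity, by period charts of radius $R^{-C}$. In this proof the exponents $C$ do not depend on $a$.

In one chart, consider the core curves of the cylinders of length at most $2$ in the surfaces $X(z)$, together with a shortest saddle connection across each cylinder. Their classes have coordinates at most $R^C$ in the lifted triangulation. So there are at most $R^C$ of them, and their holonomies are periods of half-integer classes on $Y$.

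For two such classes, the determinant of the holonomies is a quadratic form in period coordinates. Its coefficients are given by the exterior product of the projections of the two classes to $\T$. The projector onto $\T$ is flat, so its entries in any integer basis are algebraic numbers with bounded denominators. Its Galois conjugates are the orthogonal projectors onto the $\T^\sigma$. By Liouville's inequality, the quadratic form either vanishes or has norm at least $R^{-C}$.

Discard the points where one of the nonvanishing forms is less than $\epsilon^{1/2}$ in absolute value. Discard also those where one of the holonomies has length at least $1/(4R)$ and lies within $\epsilon^{1/2}$ of $\partial\Delta$. We have removed a proportion at most $R^C\epsilon^{1/4}$ of the chart.

The area of a cylinder is one of the determinants above. So on the $\epsilon$-ball about a remaining point, every cylinder of length at most $2$ has area at least $\epsilon^{1/2}/2$. A cylinder persists along a path as long as its area stays bounded below. Hence no cylinder with holonomy in $\Delta$ appears or disappears on this ball, and no holonomy crosses $\partial\Delta$. Being good is a homological condition, so $\hat N$ is constant on the ball. It remains to choose $a$ small.
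\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $\hat N_K=\min(\hat N,K)$. By \eqref{eq:EM}, the integral of $\hat N-\hat N_K$ is $O(K^{-1/6})$, both for $\nu$ and on every circle about $z_0$. Put
\[\varphi^+(z)=\sup_{z'}\big(\hat N_K(z')-\tfrac K\epsilon\dist(z,z')\big),\quad
\varphi^-(z)=\inf_{z'}\big(\hat N_K(z')+\tfrac K\epsilon\dist(z,z')\big).\]
Then $\varphi^-\le\hat N_K\le\varphi^+$ and $\|\varphi^\pm\|_{\Lip}\le2K/\epsilon$. By Lemma~\ref{lemm:regular}, $\int(\varphi^+-\varphi^-)\d\nu\le CK\epsilon^c$. Theorem~\ref{theo:equi} now gives
\[\frac1{2\pi}\int_0^{2\pi}\hat N(g_tr_\theta z_0)\d\theta=\int\hat N\d\nu+O\big(K^{-1/6}+K\epsilon^c+\varepsilon(t)K/\epsilon\big).\]
Taking $\epsilon$ and $1/K$ to be suitable powers of $\varepsilon(t)$ makes the error $O(\varepsilon(t)^\kappa)$. By \eqref{eq:sector} and Theorem~\ref{theo:bad}, parts (1) and (2) hold with
\[c(\Pi)=\frac12\int\hat N\d\nu.\]
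This constant is positive: $X$ has a good cylinder, so $\hat N\ge1$ on a nonempty open subset of $\M$.

For (3), formula \eqref{eq:xi} shows that the space $\Xi$ in \eqref{eq:Xi} contains every $e\wedge e'$ with $e\in\operatorname{span}(e_i)$ and $e'\in\operatorname{span}(e'_j)$. The inclusion \eqref{eq:Xi} holds for every $n\geq0$, and a nonzero decomposable bivector in its right side lies in a single summand. The nonzero $e\wedge e'$ form a connected set, which contains $\xi_{z_0}\in\wedge^2\T$. So they all lie in $\wedge^2\T$. Thus $\T=H^1$ and $\M=\Q$. Our count of good cylinders applies, with the same constant, to every point of $\Q$ with a dense orbit. By Theorem~\ref{theo:Pardo}, this constant is $c(m)$.
\end{proof}

\section{A power saving can fail}\label{sect:sharp}

In this section $m=1$, so $Y\in\mathcal H(2)$. The core curve of every cylinder of $Y$ contains two Weierstrass points. Let $P_h,P_v$ be the two Weierstrass points given by the midpoints of the sides of the obstacle. Call a cylinder of $Y$ \emph{special} if its core contains both. The good cylinders of $X$ are the lifts of the special ones, and each special cylinder has two lifts, of twice its length; see \cite[\S~6]{Pa1} and \cite{Pa3}. Since $c(1)=1/(2\pi^2)$, the number of special cylinders of length at most $L$ is asymptotic to
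\begin{equation}\label{eq:special}
\frac{c(\Pi)}{c(1)}\cdot\frac{L^2}{\pi\Area(Y)}.
\end{equation}

Let $\mathcal D$ be the set of tables whose obstacle has size $p_1/q_1\times p_2/q_2$, where the $p_i$ are odd, the $q_i$ are even, and $D=q_1q_2-p_1p_2$ is a prime greater than $5$. This set is dense. Indeed, fix coprime $p_1,q_1$ and let the prime $D$ grow. The solutions $(q_2,p_2)$ with the right parities form a progression of step $(2p_1,2q_1)$, and the ratios $p_2/q_2$ become dense in $(0,1)$.

\begin{lemm}\label{lemm:rational}
Let $\Pi_0\in\mathcal D$. Then $c(\Pi_0)\ne c(1)$. Moreover, for each $L$ outside a discrete set, $N_{good}(L,\cdot)$ is constant near $\Pi_0$.
\end{lemm}

\begin{proof}
After the axes are rescaled, $Y$ is a cover of $\R^2/\Z^2$ of degree $D$, with its zero over the origin. The points $P_h,P_v$ lie over $(\frac12,0)$ and $(0,\frac12)$. The other three regular Weierstrass points lie over $(\frac12,\frac12)$. So $P_h,P_v$ are the two regular Weierstrass points whose fibers contain no other one.

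By Hubert--Leli\`evre~\cite{HL}, the $\mathrm{SL}(2,\Z)$-orbit of $Y$ consists of all surfaces in $\mathcal H(2)$ with $D$ squares and exactly one Weierstrass point over the origin. By Leli\`evre--Royer~\cite{LR}, it has $\frac3{16}(D-1)(D^2-1)$ elements. Let $\pi_k$ be the proportion of them that have a horizontal special cylinder of length $k$. Rational directions are distributed among the cusps in proportion to their widths \cite[\S~6]{GJ}. So the number of special cylinders of length at most $L$ is asymptotic to $\frac3\pi L^2\sum_k\pi_kk^{-2}$. By \eqref{eq:special},
\[\frac{c(\Pi_0)}{c(1)}=3D\sum_{k\le D}\frac{\pi_k}{k^2}.\]

The term $k=D$ comes from one-cylinder surfaces. Such a surface belongs to the orbit exactly when its three horizontal saddle connections have odd length, and its cylinder is then special. There are $(D^2-1)/8$ ordered triples of odd lengths and $D$ twists, and each surface is obtained three times. Hence this term equals $2/(3(D-1))$, which is $-2/3$ modulo $D$. Every other term has denominator prime to $D$ and is $0$ modulo $D$. Since $D>5$, the sum is not $1$.

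For the second claim, note that the special cylinders of $Y$ persist on nearby surfaces. Conversely, take straight segments of bounded length from $P_h$ to $P_v$ on surfaces tending to $Y$. Any limit projects to a straight path on the torus from $(\frac12,0)$ to $(0,\frac12)$. Its slope is a quotient of odd integers, so it misses the origin. The limit is therefore a regular geodesic through $P_h$ and $P_v$, and lies on the core of a special cylinder of $Y$. So no new special cylinder of bounded length appears near $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sharp}]
Let $\mathcal O_j$ be the interior of the set of $\Pi\in\WT(1)$ for which some $L>j$ satisfies
\[\Big|N_{good}(L,\Pi)-c(1)\frac{\pi L^2}{\Area(\Pi/\Z^2)}\Big|>L^{2-1/j}.\]
By Lemma~\ref{lemm:rational}, $\mathcal O_j$ contains $\mathcal D$, so it is open and dense. The tables in $\bigcap_j\mathcal O_j$ that satisfy the hypothesis of Theorem~\ref{theo:main}(3) form a residual set. For these tables $c(\Pi)=c(1)$, and $N_{good}$ has no power saving. By Theorem~\ref{theo:bad}, neither has $N$.
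\end{proof}

\end{document}
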